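\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent{\textbf{Proof:}}}{$\blacksquare$\vskip\belowdisplayskip}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bA}{\mathbf{A}}

\title{Colouring Random Graphs Beyond the Freezing Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reconstruction and freezing thresholds for $k$-colourings both lie at degree $k[\log k+\log\log k+O(1)]$, and each has been proposed as the point where colouring a sparse random graph becomes hard. We give a linear time algorithm which $k$-colours Erd\H{o}s-R\'enyi and random regular graphs of degree $\Delta\leq k[\log k+2\log\log k-O(1)]$, beyond both thresholds. On random regular graphs we show that the coefficient $2$ is optimal for local algorithms. Both results come from finding the largest density of a factor of i.i.d.\ independent set in the $\Delta$-regular tree to second order: it is $[\log\Delta+(1+o(1))\log\log\Delta]/\Delta$.
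\end{abstract}

\section{Introduction}

A sparse random graph is $k$-colourable up to average degree about $2k\log k$, but efficient algorithms are known to find a colouring only up to about $k\log k$. The standard explanation is a change in the geometry of the set of colourings. At the reconstruction threshold this set is predicted to break into clusters, and at the freezing threshold the clusters acquire vertices whose colours cannot be changed. Sly \cite{Sly09} showed that both thresholds are $k[\log k+\log\log k+O(1)]$. Sly and Zhang \cite{SlyZhang} showed that they differ, and asked which of them is responsible for the computational difficulty.

We show that an algorithm can pass both, by $(1-o(1))k\log\log k$. It runs in linear time and reaches degree $k[\log k+2\log\log k-O(1)]$. We also prove that no local algorithm on random regular graphs improves on the coefficient $2$. The threshold for local algorithms was previously known only to first order.

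\subsection{Definitions}

Let $T$ be the infinite tree in which every vertex has $\Delta\geq3$ neighbours, and fix a vertex $\rho$. Give the vertices i.i.d.\ labels $\xi=(\xi_v)$. A \emph{factor of i.i.d.}, or simply a \emph{factor}, is a configuration $X=\Phi(\xi)$, where $\Phi$ is measurable and commutes with the automorphisms of $T$. The label space is any standard probability space, so further independent labels may always be introduced. A random set of vertices is a \emph{factor set} if its indicator is a factor.

A factor is a \emph{local rule} if $X_v$ depends only on the labels within some fixed distance $R$ of $v$. All but $o(n)$ vertices of a random $\Delta$-regular graph on $n$ vertices have a tree as their $R$-neighbourhood. A local rule can be run at these vertices, and the statistics of its output converge to those on $T$.

\begin{definition}
We say that $k$-colouring is \emph{locally solvable} at degree $\Delta$ if for every $\epsilon>0$ there is a local rule which gives each vertex one of $k$ colours or leaves it blank, never gives adjacent vertices the same colour, and leaves $\rho$ blank with probability at most $\epsilon$.
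\end{definition}

The radius $R$ may depend on $k$, $\Delta$ and $\epsilon$ in any way. Colour classes are independent sets, whose densities we measure in units of $1/\Delta$.

\begin{definition}
The \emph{size} of a factor set $A$ is $|A|=\Delta P(\rho\in A)$. We write $\alpha(\Delta)$ for the supremum of $|I|$ over factor sets $I$ which are independent sets of $T$.
\end{definition}

Logarithms are natural. An event holds with high probability (w.h.p.) if its probability tends to $1$ as $n\to\infty$ with $k$ and $\Delta$ fixed.

\subsection{Background}

By \cite{Sly09}, the reconstruction threshold for colourings of a tree lies between $k[\log k+\log\log k+1-\log 2-o(1)]$ and the freezing threshold $k[\log k+\log\log k+1+o(1)]$. The third term is strictly less than $1$ \cite{SlyZhang} and is predicted to be about $0.871$ \cite{BS1}. Molloy \cite{Molloy} proved that the freezing threshold of the tree is also the point where a typical colouring of $G(n,\Delta/n)$ acquires a linear number of frozen vertices.

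Greedy algorithms colour random graphs up to degree $(1+o(1))k\log k$ \cite{GM,AM}. Galanis and Zhang \cite{GZ} have recently given an algorithm for sampling colourings of $G(n,\Delta/n)$ under non-reconstruction. We know of no earlier algorithm proved to work above the freezing threshold for large $k$.

For independent sets, greedy rules give $\alpha(\Delta)\geq\log\Delta-O(1)$ \cite{LW}, in line with Shearer's bound \cite{Shearer}. Gamarnik and Sudan \cite{GS} showed that local rules cannot find maximum independent sets in random regular graphs of large degree. Rahman and Vir\'ag \cite{RV} proved that $\alpha(\Delta)=(1+o(1))\log\Delta$, and Wein \cite{Wein} proved the corresponding bound for low degree polynomials. These results place the threshold for local colouring at $(1+o(1))k\log k$, which does not distinguish it from reconstruction or freezing. Our main result does.

\begin{theorem}\label{t:main}
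There is an absolute constant $C$ such that the following holds for all large $k$. If
\[
\Delta\leq k[\log k+2\log\log k-C]
\]
then a randomized algorithm running in time $O_k(n)$ finds w.h.p.\ a proper $k$-colouring of $G(n,\Delta/n)$, and of the random $\Delta$-regular graph. Moreover $k$-colouring is locally solvable at every such integer degree. If
\[
\Delta\geq k[\log k+2\log\log k+3(\log\log k)^{4/5}]
\]
then $k$-colouring is not locally solvable at degree $\Delta$.
\end{theorem}

It follows from a result on independent sets.

\begin{theorem}\label{t:ind}
For all large $\Delta$,
\[
-5\leq\alpha(\Delta)-\log\Delta-\log\log\Delta\leq2(\log\log\Delta)^{4/5},
\]
and the lower bound is attained by a local rule.
\end{theorem}

Several ingredients come from earlier work. The upper bound compares correlated runs of one rule, as in \cite{GS,RV}, and chooses each run to contain a prescribed quantity of new vertices, as in \cite{Wein}. What is new is the control of changes among vertices which have already appeared. A crude count of these costs an error far larger than $\log\log\Delta$. The algorithm works in rounds of random activations, as in \cite{LW}, and uses exchange moves which are standard in local search \cite{ARW}. Colouring by repeatedly removing independent sets goes back to \cite{GM}.

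\subsection{Applications to Statistical Physics}

The cavity method identifies the reconstruction threshold with the clustering of the uniform measure on colourings \cite{KMRSZ}. Both clustering \cite{AC} and freezing \cite{ZK} have been put forward as barriers to algorithms. A search algorithm need not output a typical solution, and one may ask how much it gains from this freedom. For hypergraph $2$-colouring, the biased measures studied in \cite{BS2} are predicted to delay clustering only in the third term of the expansion.

For graph colouring, Theorem \ref{t:main} shows that the gain appears in the second term. On an interval of degrees of length $(1-o(1))k\log\log k$, almost all colourings of $G(n,\Delta/n)$ are frozen \cite{Molloy}, and yet a colouring can be found in linear time.

A reconstruction threshold does still match the limit of local algorithms, but it belongs to a single colour class. The hardcore model on $T$ has its reconstruction threshold at fugacity $(\log\Delta)^{2+o(1)}$ \cite{BW,BST}. This corresponds to density $[\log\Delta+(1+o(1))\log\log\Delta]/\Delta$, the value in Theorem \ref{t:ind}. Setting this density equal to $1/k$ and using $\log\Delta=\log k+\log\log k+o(1)$ gives the coefficient $2$.

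\subsection{Open Problem}

Does $\alpha(\Delta)-\log\Delta-\log\log\Delta$ converge? Our upper bound is proved only for factors on the regular tree. It would be interesting to extend it to $G(n,\Delta/n)$ and to low degree polynomials. We make no claim about general polynomial time algorithms.

\section{Proofs}

Throughout, $\Delta$ is large and
\[
L=\log\Delta,\qquad \ell=\log\log\Delta.
\]
Constants in $O(\cdot)$ are absolute, and $o(\cdot)$ refers to $\Delta\to\infty$. Fix an edge $uv$ of $T$. For factor sets $A,B$ of the same labels put
\[
e(A,B)=\Delta^2P(u\in A,\ v\in B).
\]
For a factor $X$ with finitely many values put $\cH(X)=\Delta H(X_\rho)$, where $H$ is Shannon entropy. Likewise $\cH(X\mid Y)=\Delta H(X_\rho\mid Y_\rho)$, and $\cH(X\mid\cG)=\Delta H(X_\rho\mid\cG)$ for a sigma-algebra $\cG$. The binary entropy of $p$ is at most $p\log(e/p)$, so for factor sets $Y\subseteq W$,
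\begin{equation}\label{e:describe}
\cH(Y\mid W)\leq|Y|\log\frac{e|W|}{|Y|}\leq|Y|(1+\log|W|)+1.
\end{equation}
In particular $\cH(Y)\leq|Y|L$ when $|Y|\geq e$.

We use the edge-vertex inequality (see \cite{Rahman,BaSz}): every factor $X$ with finitely many values satisfies $\Delta H(X_u,X_v)\geq2(\Delta-1)H(X_\rho)$. In terms of mutual information,
\begin{equation}\label{e:edgevertex}
\Delta^2\,\mathrm{MI}(X_u;X_v)\leq2\cH(X).
\end{equation}
For probability measures $\mu,\nu$, an event $R$ and $\beta>0$, the variational formula for relative entropy gives
\begin{equation}\label{e:variational}
\mathrm{KL}(\mu\|\nu)\geq-\beta\mu(R)-\log\int e^{-\beta1_R}\,d\nu\geq(1-e^{-\beta})\nu(R)-\beta\mu(R).
\end{equation}

Identify a factor set $A$ with the event $\{\rho\in A\}$, so that size is a measure of total mass $\Delta$. For a list $\bA=(A_0,\ldots,A_m)$ of factor sets, let $N(\bA)$ be the measure of $\bigcup_jA_j\times A_j$ under the product of this measure with itself.

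\begin{lemma}\label{l:list}
For every list $\bA$ and every $\beta>0$,
\[
2\cH(\bA)-(1-e^{-\beta})N(\bA)+\beta\sum_je(A_j,A_j)\geq0.
\]
If all the $A_j$ are independent sets then $2\cH(\bA)\geq N(\bA)$.
\end{lemma}

\begin{proof}
Let $X_w=\{j:w\in A_j\}$. Apply \eqref{e:variational} with $\mu$ the law of $(X_u,X_v)$, $\nu$ the product of its marginals, and $R$ the event that the two index sets meet. Then $\Delta^2\nu(R)=N(\bA)$ and $\Delta^2\mu(R)\leq\sum_je(A_j,A_j)$, so \eqref{e:edgevertex} gives the first claim. For the second, let $\beta\to\infty$.
\end{proof}

We produce lists by resampling. Let $A=\Phi(\xi)$ be a factor set. Let $\cG$ be generated by all labels introduced so far, including $\xi$, and let $W\supseteq A$ be a factor set of these labels. Using new randomness, form $\xi^t$ by resampling each label of $\xi$ independently with probability $t$. Then $A^t=\Phi(\xi^t)$ has the same law as $A$. We write $\hat A^t$ for a second copy, made from $\xi$ by an independent resampling.

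\begin{lemma}\label{l:resample}
Let $z=|A^t\setminus A|$, $B=A^t\cap W$ and $\hat B=\hat A^t\cap W$.
\begin{enumerate}
\item[(i)] As $t$ ranges over $[0,1]$, $|A^t\setminus W|$ takes every value between $0$ and $|A|(1-|W|/\Delta)$.
\item[(ii)] $|A\setminus A^t|=z$ and $|A^t\setminus\hat A^t|\geq z$.
\item[(iii)] If $|W|\leq L^4$ then $\cH(B\mid\cG)\leq\cH(B\mid A,W)\leq10z\ell+1$.
\item[(iv)] $e(B,\hat B)\leq4\cH(B\mid\cG)+2e(A,A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sum_jf_j$ be the Hoeffding decomposition of $1_{\rho\in A}$ by degree, so that $P(\rho\in A^t\mid\cG)=\sum_j(1-t)^jf_j$. This is continuous in $t$ in $L^2$. At $t=0$ we have $A^t\subseteq W$, and at $t=1$ the set $A^t$ is independent of $W$, which gives (i). Part (ii) follows from $|A^t|=|A|$ and
\[
|A^t\cap\hat A^t|=\Delta\sum_j(1-t)^{2j}Ef_j^2\leq\Delta\sum_j(1-t)^jEf_j^2=|A^t\cap A|.
\]
For (iii), apply \eqref{e:describe} to $B\triangle A\subseteq W$, which has size at most $2z$.

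For (iv), let $B_1,\ldots,B_m$ be copies of $B$ made by independent resamplings. They are i.i.d.\ given $\cG$. The conditional probability of a sequence of values at $\rho$, or at $(u,v)$, depends only on how often each value occurs. Hence the mutual information between such a sequence and $\cG$ is $O(\log m)$, and its entropy is $m$ times the conditional entropy of one term, plus $O(\log m)$. Apply \eqref{e:edgevertex} to $(B_1,\ldots,B_m)$, divide by $m$ and let $m\to\infty$ to get
\[
\Delta^2\,\mathrm{MI}(1_{u\in B};1_{v\in B}\mid\cG)\leq2\cH(B\mid\cG).
\]
Now use \eqref{e:variational} conditionally on $\cG$, with $\beta=1$ and $R=\{(1,1)\}$. It shows that the left side is at least $\frac12e(B,\hat B)-e(B,B)$. Finally $e(B,B)\leq e(A,A)$.
\end{proof}

\subsection{Limits of Local Rules}

Suppose that a resampled copy of an independent set of size $x$ is added to a list. A unit of vertices appearing for the first time costs about $L$ in entropy and adds about $x$ to $N/2$. A unit of displaced vertices costs about $\log x\approx\ell$. When $x>L+\ell$ we may therefore hope to contradict Lemma \ref{l:list}. The difficulty is that the copy may change mostly on vertices already in the list, which costs entropy and need not increase $N$.

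We bound such changes by taking the union of two copies, which is a large set with few edges. Let $K$ be a large absolute constant, fixed in Lemma \ref{l:soft}, and define
\[
\kappa=L+K\ell^{3/2},\qquad F(A)=(|A|-\kappa)_+^2-4\ell\,e(A,A).
\]
Let $F^*$ be the supremum of $F$ over all factor sets. Then $0\leq F^*\leq\Delta^2$.

\begin{lemma}\label{l:old}
In the setting of Lemma \ref{l:resample}, let $y=|A^t\setminus W|$ and $h=\cH(B\mid\cG)$. Then
\[
z\leq2y+\kappa-|A|+\sqrt{F^*+32\ell h+24\ell\,e(A,A)}.
\]
\end{lemma}

\begin{proof}
Let $Z=B\cup\hat B$. By Lemma \ref{l:resample}(ii),
\[
|Z|\geq|A^t\cup\hat A^t|-2y\geq|A|+z-2y.
\]
By Lemma \ref{l:resample}(iv),
\[
e(Z,Z)\leq2e(B,B)+2e(B,\hat B)\leq8h+6e(A,A).
\]
The claim now follows from $F(Z)\leq F^*$.
\end{proof}

The argument has two stages. The first gives a weaker bound, but one which applies to sets containing edges.

\begin{lemma}\label{l:soft}
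If $K$ is a large enough absolute constant then $F^*=0$ for all large $\Delta$. In particular $\alpha(\Delta)\leq\kappa$.
\end{lemma}

\begin{proof}
Suppose that $F^*>0$, and choose $A$ with $F(A)\geq F^*/2$. Put $x=|A|$ and $y=x-L$. Then
\begin{equation}\label{e:softA}
y>K\ell^{3/2},\qquad F^*\leq2y^2,\qquad4\ell\,e(A,A)\leq y^2.
\end{equation}
For a list $\bA$, let $\Sigma(\bA)\geq0$ be the expression in Lemma \ref{l:list} with $\beta=\ell$. For the list consisting of $A$ alone,
\[
0\leq\Sigma(A)\leq2xL-(1-1/L)x^2+x^2/4,
\]
so $x\leq3L$ and $\Sigma(A)\leq6L^2$.

Let $A_0=A$. For $1\leq j\leq\lceil L^2\rceil$ put $W=A_0\cup\cdots\cup A_{j-1}$, and let $A_j=A^t$ be a new resampled copy of $A$, with $t$ chosen so that $|A_j\setminus W|=y$. Inductively $|W|\leq x+jy\leq L^4$, so such a $t$ exists by Lemma \ref{l:resample}(i).

Let $z=|A_j\setminus A|$. Lemma \ref{l:old}, Lemma \ref{l:resample}(iii) and \eqref{e:softA} give
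\[
z\leq2y+\sqrt{8y^2+32\ell(10z\ell+1)}.
\]
Hence $z=O(y+\ell^2)$, with a constant which does not depend on $K$. Describing $A_j\setminus W$ and $A_j\cap W$ separately,
\[
\cH(A_j\mid A_0,\ldots,A_{j-1})\leq yL+O(y\ell+\ell^3)\leq yL+y^2/10,
\]
where the last step holds for $K$ large by \eqref{e:softA}.

Every pair in $A_j\times A_j$ with a member outside $W$ is new. So adding $A_j$ increases $N$ by at least $x^2-(x-y)^2=2Ly+y^2$, and changes $\Sigma$ by at most
\[
2yL+y^2/5-(1-1/L)(2Ly+y^2)+y^2/4\leq-y^2/2.
\]
After $\lceil L^2\rceil$ steps $\Sigma$ is negative, a contradiction.
\end{proof}

In the second stage the list is made of short blocks. Each block opens with a copy containing many vertices which are new to the whole list. Any vertex which later enters the block must avoid most of these, so it contributes to $N$ even if it appeared in an earlier block.

\begin{lemma}\label{l:upper}
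For all large $\Delta$ we have $\alpha(\Delta)\leq L+\ell+2\ell^{4/5}$.
\end{lemma}

\begin{proof}
Put $\eta=\ell^{4/5}$ and suppose that $\alpha(\Delta)>L+\ell+2\eta$. Choose an independent factor set $I=\Phi(\xi)$ of size $x\geq\alpha(\Delta)-1$. By Lemma \ref{l:soft} we have $x\leq2L$ and $F^*=0$. So for any copy of $I$, Lemma \ref{l:old} gives
\begin{equation}\label{e:oldI}
z\leq2y+K\ell^{3/2}+\sqrt{32\ell h}.
\end{equation}
We construct a list of copies of $I$ for which $\Sigma=\cH-N/2$ is negative, contradicting Lemma \ref{l:list}. The list starts with $I$, so initially $\Sigma\leq2L^2$. We append $\lceil L^2\rceil$ blocks $(I_0,I_1,\ldots,I_m)$, where $m=\lceil\ell^4\rceil$.

Consider one block, and let $U$ be the union of all sets listed before it. Each block will add at most $\ell^2+m\eta$ to the size of this union, so $|U|\leq L^3$.

\medskip\noindent\emph{The first set of the block.}
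Let $I_0=I^t$, with $t$ chosen so that $|I_0\setminus U|=\ell^2$. By \eqref{e:oldI} and Lemma \ref{l:resample}(iii), $|I_0\setminus I|=O(\ell^2)$. Adding $I_0$ therefore increases $\cH$ by at most $\ell^2L+O(\ell^3)$. It increases $N/2$ by at least $\ell^2x-\ell^4/2$. Hence $\Sigma$ increases by at most $O(\ell^4)$.

\medskip\noindent\emph{The later sets.}
Let $\xi'$ be the resampled labels with $I_0=\Phi(\xi')$. For $1\leq i\leq m$ put
\[
V=I_0\cup\cdots\cup I_{i-1},\qquad S=I_0\cap\cdots\cap I_{i-1}.
\]
Obtain $I_i$ by a new resampling of $\xi'$, with $t$ chosen so that $|I_i\setminus V|=\eta$. Put $z=|I_i\setminus I_0|$.

There are no edges between $S$ and $V$. So $(I_i\cap V)\cup S$ is an independent factor set, of size $x-\eta+|S\setminus I_i|$. Since $\alpha(\Delta)\leq x+1$,
\begin{equation}\label{e:displaced}
|S\setminus I_i|\leq\eta+1.
\end{equation}
This holds at every step, so $|V\setminus S|\leq(2\eta+1)m\leq\ell^5$.

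Given $I_0,\ldots,I_{i-1}$, the set $I_i\cap V$ is determined by $S\setminus I_i$ together with the part of $I_i\triangle I_0$ inside $V\setminus S$. By \eqref{e:describe} and \eqref{e:displaced},
\begin{align*}
\cH(I_i\cap V\mid I_0,\ldots,I_{i-1})&\leq(\eta+1)(1+\log2L)+2z(1+5\log\ell)+2\\
&=\eta\ell+O(\ell+z\log\ell).
\end{align*}
This also bounds $h$ in \eqref{e:oldI}, applied with $A=I_0$, $W=V$ and $y=\eta$. It follows that $z=O(\ell^{3/2})$. As $\eta^2=\ell^{8/5}$, we conclude that
\begin{equation}\label{e:oldcost}
\cH(I_i\cap V\mid I_0,\ldots,I_{i-1})\leq\eta\ell+o(\eta^2).
\end{equation}

Split $I_i\setminus V$ into its part $Y_1$ outside $U$ and its part $Y_2$ inside $U$, of sizes $\eta_1$ and $\eta_2=\eta-\eta_1$. By \eqref{e:describe}, their entropy given the earlier sets is at most
\[
\eta_1(1+L)+\eta_2(1+3\ell)+2.
\]
Every earlier set of the list lies in $U$ or in $V$. So the pairs in
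\[
Y_1\times(I_i\cap V)\qquad\text{and}\qquad Y_2\times\big((I_i\cap I_0)\setminus U\big),
\]
and their transposes, are distinct and have not been counted before. Thus $N/2$ increases by at least $\eta_1(x-\eta)+\eta_2(\ell^2-z)$. Together with \eqref{e:oldcost}, this shows that $\Sigma$ changes by at most
\[
\eta\ell+\eta_1(1+L-x+\eta)+\eta_2(1+3\ell-\ell^2+z)+o(\eta^2).
\]
Both brackets are at most $-\ell-\eta+2$, so the change is at most $-\eta^2/2$.

\medskip
A whole block therefore changes $\Sigma$ by at most $O(\ell^4)-m\eta^2/2\leq-3$. After $\lceil L^2\rceil$ blocks $\Sigma$ is negative.
\end{proof}

\subsection{The Algorithm}

A greedy rule stops near size $L$, when few vertices are left with no neighbour in the set. At that point about $L$ times as many vertices have exactly one neighbour in it. Exchanging such a vertex with its neighbour preserves the size, and creates new vertices with no neighbour or one neighbour in the set. These exchanges sustain themselves up to size $L+\ell-O(1)$.

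\begin{lemma}\label{l:lower}
For all large $\Delta$ there is a local rule giving an independent set of size greater than $L+\ell-5$.
\end{lemma}

\begin{proof}
Let $R_1=\lceil6L\rceil$. Each vertex independently receives a role. It is \emph{idle}, an \emph{adder} or a \emph{swapper} with probability $\frac14$ each, and an \emph{$r$-starter} with probability $1/(4R_1)$ for each $1\leq r\leq R_1$.

The rule maintains disjoint sets $S$ and $J$, initially empty, whose union is an independent set. Write $x=|S|+|J|$. In each round some vertices are \emph{eligible}. Each of these becomes \emph{active} independently, with a probability depending on the round and its role. An active vertex with no active neighbour \emph{enters}. Sizes are deterministic, so these probabilities are constants which we choose round by round.

\medskip\noindent\emph{First phase.}
In round $r$ the eligible vertices are the $r$-starters with no neighbour in $S$, and entering vertices join $S$. We st.op the phase once $x\geq L-3\ell$. We then delete vertices of $S$ independently, so as to lower its size by $\frac12$.

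\medskip\noindent\emph{Second phase.}
At the start of a round let $X$ be the set deleted from $S$ in the preceding step. The eligible vertices are those with no neighbour in $J$ and at least one neighbour in $X$ which are either
\begin{itemize}
\item adders with no neighbour in $S$, or
\item swappers with exactly one neighbour in $S$.
\end{itemize}
Entering vertices join $J$, and their neighbours in $S$ are deleted. Each entering swapper causes one deletion, so by mass transport the deleted size is at most the size of the set of entering swappers. We delete further vertices of $S$ independently until these two sizes are equal. Thus $S\cup J$ remains independent, and $x$ increases by the size of the set of entering adders.

\medskip\noindent\emph{One round.}
No vertex is eligible twice. Indeed $S$ only shrinks in the second phase, and a vertex can be eligible only just after its number of neighbours in $S$ has dropped to the required value.

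Compare the process with the one in which $v$ is made idle. A vertex has no effect on others before it is active. So the two processes agree away from $v$ up to and including the choice of active vertices in the round when $v$ is eligible. When $v$ is idle, the $\Delta$ branches at $v$ evolve independently with the same law.

Let $A$ be one of $S$, $J$, $X$ at the start of a round, or the active set of that round. These four sets are disjoint. If $M$ is the number of idle neighbours of $u$, then by symmetry
\[
P(u\in A\mid v\text{ idle})=4E[1_{u\in A}M/\Delta].
\]
Since $M$ is Binomial$(\Delta,\frac14)$, Hoeffding's inequality gives
\[
\Delta P(u\in A\mid v\text{ idle})=|A|(1+O(\Delta^{-1/3}))+O(\Delta^{-1}).
\]
We will always have $x\leq2L$ and an active set of size at most $1$. In the second phase we will also have $\frac16\leq|X|\leq\frac12$ and $|S|\geq L/3$. The multinomial distribution of the states of the neighbours of $v$ now gives the following estimates.
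\begin{enumerate}
\item[(a)] In the first phase the eligible set has size $(1+o(1))\Delta e^{-x}/(4R_1)$.
\item[(b)] In the second phase the eligible adders ($b=0$) and the eligible swappers ($b=1$) have size
\[
(1+o(1))\,\tfrac14\Delta|S|^be^{-x}(1-e^{-|X|})\geq\tfrac1{30}\Delta|S|^be^{-x}.
\]
\item[(c)] If the active set has size $a\leq1$, then an active vertex of any role enters with probability $(1+o(1))e^{-a}\geq\frac13$.
\end{enumerate}

\medskip\noindent\emph{The schedule.}
While $x<L-3\ell$, the size in (a) is at least $L^2/25$, and we activate a set of size $\frac12$. By (c) the first phase ends within $R_1$ rounds.

We run the second phase for at most $\lfloor L\rfloor$ rounds, stopping as soon as $x>L+\ell-5$. In each round we activate swappers of size $\frac12$ and adders of size $\frac1{30}\min(1,\Delta e^{-x})$. By (c) the next deleted set has size between $\frac16$ and $\frac12$, so throughout
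\[
|S|\geq L-3\ell-\tfrac12-\tfrac12L\geq L/3.
\]
By (b) the eligible swappers have size at least $e^5/90>\frac12$, and there are enough eligible adders. So the schedule is feasible.

Each round increases $x$ by at least $\frac1{90}\min(1,\Delta e^{-x})$. Hence $x\geq L$ after $O(\ell)$ rounds, and from then on $e^x/\Delta$ increases by at least $\frac1{90}$ per round. After $\lfloor L\rfloor$ rounds we would have $e^x/\Delta\geq(L-O(\ell))/90>e^{-5}L$. So the rule stops with $x>L+\ell-5$.
\end{proof}

The final inequality is strict, so the finitely many probabilities in this rule may be replaced by nearby rationals.

To pass to colourings we use the correlation bound of Backhausz, Szegedy and Vir\'ag \cite{BSV}. For a square integrable factor on the $D$-regular tree, the values at two vertices at distance $j$ have correlation at most $(j+1-2j/D)(D-1)^{-j/2}$ in absolute value. Taking $j=2$, the number of vertices of a factor set among any given neighbours of a vertex has variance at most $D$.

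\begin{lemma}\label{l:colour}
There is an absolute constant $C_1$ such that the following holds for all large real $\Delta$, all $\Delta'\leq\Delta$ and all $k\geq\Delta/(L+\ell-C_1)$. The graph $G(n,\Delta'/n)$ and the random $\Delta'$-regular graph can be $k$-coloured w.h.p.\ in time $O_\Delta(n)$. For integer $\Delta'\geq3$, $k$-colouring is locally solvable at degree $\Delta'$.
\end{lemma}

\begin{proof}
Put $s(D)=\log D+\log\log D-5$ and
\[
D_0=\lceil\Delta(1+1/L)\rceil,\qquad D_{i+1}=\lfloor D_i(e^{-1/L}+L^{-2})\rfloor,\qquad k_i=\left\lceil\frac{D_i}{L\,s(D_i)}\right\rceil.
\]
Let $i_*$ be the first index with $D_{i_*}\leq\Delta/L^3$. Then $i_*=O(L\ell)$, and $e^{-i_*/L}\leq L^{-3}$ because $D_{i+1}\geq D_ie^{-1/L}$. Let $R$ bound the radii of the rules of Lemma \ref{l:lower} for the degrees $D_0,\ldots,D_{i_*}$.

First set aside the vertices of degree greater than $D_0$. Then set aside those on a remaining cycle of length at most $2R+3$. The expected fraction set aside is at most $e^{-\Delta/(3L^2)}$ plus a term which vanishes as $n\to\infty$. Call a vertex \emph{live} if it is uncoloured and has not been set aside.

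At the start of stage $i$, for $0\leq i<i_*$, the live graph will have maximum degree at most $D_i$. Attach auxiliary trees to it, so that the $(R+1)$-neighbourhood of every live vertex is that of the $D_i$-regular tree. Run $k_i$ independent copies of the rule of Lemma \ref{l:lower}, each with a new colour. Give each live vertex the first colour whose set contains it, if there is one. Then set aside every uncoloured live vertex with more than $D_{i+1}$ uncoloured live neighbours.

Condition on the live graph at the start of the stage. A live vertex stays uncoloured with probability at most $(1-s(D_i)/D_i)^{k_i}\leq e^{-1/L}$. Its number of uncoloured live neighbours has mean at most $D_ie^{-1/L}$ and variance at most $D_i$. By Chebyshev's inequality it is set aside with probability at most $L^4/D_i$.

After all the stages, the expected fraction of uncoloured vertices, including those set aside, is at most
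\[
e^{-i_*/L}+i_*L^7/\Delta+2e^{-\Delta/(3L^2)}\leq2L^{-3}
\]
for large $n$. Being uncoloured is a local property. By the law of large numbers for local statistics of these random graphs, w.h.p.\ at most $3L^{-3}n$ vertices are uncoloured.

By Lemma \ref{l:sparse}, w.h.p.\ every nonempty set of uncoloured vertices spans a graph of average degree less than $2Q$, where $Q=O(\Delta/L^3)$. Repeatedly remove the layer of uncoloured vertices whose current degree in this graph is at most $4Q$. Each layer contains at least half of what remains. Colour the layers greedily in reverse order, with $4Q+1$ new colours.

The result is a proper colouring. By Lemma \ref{l:sum} it uses at most
\[
\sum_{i<i_*}k_i+4Q+1\leq\frac{\Delta}{L+\ell-C_1}
\]
colours, for a suitable absolute constant $C_1$. The stages examine a bounded neighbourhood of each vertex and the last step takes linear time.

Only the last step is not local. To make it local, leave blank all but the first $j$ layers, which loses at most $2^{-j}n$ vertices. Give each vertex a uniform rank in $\{1,\ldots,M\}$, and leave it blank if a neighbour has the same rank. This loses an expected fraction at most $\Delta/M$ of a $\Delta'$-regular graph. Colour each layer in order of rank. For $j$ and $M$ large, this local rule leaves an arbitrarily small expected fraction of the random $\Delta'$-regular graph blank. By local convergence the same holds on the tree.
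\end{proof}

\subsection{Main Theorem}

\begin{proof}(Theorems \ref{t:main} and \ref{t:ind})
Lemmas \ref{l:upper} and \ref{l:lower} prove Theorem \ref{t:ind}.

If $\Delta=(1+o(1))k\log k$ then $L+\ell=\log k+2\log\log k+o(1)$. So the first part of Theorem \ref{t:main} is Lemma \ref{l:colour} applied at $k[\log k+2\log\log k-C]$, with $C=C_1+1$.

For the second part, suppose that $k$-colouring is locally solvable at degree $\Delta$. For every $\epsilon>0$ some colour class is an independent factor set of size at least $(1-\epsilon)\Delta/k$. Hence by Lemma \ref{l:upper},
\[
k\geq\frac{\Delta}{\alpha(\Delta)}\geq\frac{\Delta}{L+\ell+2\ell^{4/5}}.
\]
The right side is increasing for large $\Delta$, and it exceeds $k$ at $\Delta=k[\log k+2\log\log k+3(\log\log k)^{4/5}]$. So $\Delta$ is smaller than this value.
\end{proof}

\subsection*{Remarks}

The rule of Lemma \ref{l:lower} has radius $O(\log\Delta)$. By attaching auxiliary trees as in Lemma \ref{l:colour}, it applies to any graph of maximum degree at most $\Delta$ whose girth exceeds a large multiple of $\log\Delta$. For large $\Delta$ every such graph has an independent set containing a fraction $(\log\Delta+\log\log\Delta-5)/\Delta$ of its vertices. For these graphs this improves the second term of Shearer's bound \cite{Shearer}.

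Lemma \ref{l:upper} holds for all measurable factors, with no bound on the radius. Also, the second part of Theorem \ref{t:main} uses only one colour class. It therefore excludes rules which leave a fraction $1/\log k$ of the vertices blank as well.

\appendix
\section{Appendix}

We give the two estimates used in Lemma \ref{l:colour}, in the notation of its proof.

\begin{lemma}\label{l:sparse}
Let $\gamma=3L^{-3}$ and $Q=\lceil e^2\gamma\Delta\rceil$. In both random graph models, w.h.p.\ every set of $r$ vertices with $1\leq r\leq\gamma n$ spans fewer than $Qr$ edges.
\end{lemma}

\begin{proof}
For regular graphs it suffices to treat the configuration model, which is simple with probability bounded away from $0$. There a set of $r\leq\gamma n$ vertices contains at most $(\Delta'r)^2/2$ pairs of half-edges and spans at most $\Delta'n/4$ edges. Any $j\leq\Delta'n/4$ given pairs are all matched with probability at most $(\Delta'n/2)^{-j}$. So the set spans at least $j$ edges with probability at most $(e\Delta r^2/(jn))^j$. The same bound holds in $G(n,\Delta'/n)$.

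Take $j=Qr$. The expected number of sets of $r$ vertices which violate the claim is at most
\[
\left[\frac{en}{r}\left(\frac{r}{e\gamma n}\right)^{Q}\right]^r
=\left[\frac{e^{1-Q}}{\gamma}\left(\frac{r}{\gamma n}\right)^{Q-1}\right]^r
\leq\left(\frac{r}{2\gamma n}\right)^r.
\]
The sum over $1\leq r\leq\gamma n$ tends to $0$ as $n\to\infty$.
\end{proof}

\begin{lemma}\label{l:sum}
We have $\sum_{i<i_*}k_i\leq\Delta/(L+\ell-O(1))$.
\end{lemma}

\begin{proof}
Let $t_i=D_i/D_0$ and $\theta=1-1/L+2/L^2$. For $i<i_*$ we have $\frac12L^{-3}\leq t_i\leq\theta^i$ and $s(D_i)\geq s(D_0)-2\log(1/t_i)$. Since $t\log(1/t)\leq\sqrt t$,
\[
\frac{D_i}{s(D_i)}\leq\frac{D_0}{s(D_0)}\left(\theta^i+O(\theta^{i/2}/L)\right).
\]
Now $\sum_i\theta^i=L+O(1)$ and $\sum_i\theta^{i/2}=O(L)$, so
\[
\sum_{i<i_*}k_i\leq i_*+(1+O(1/L))\frac{D_0}{s(D_0)}\leq\frac{\Delta}{L+\ell-O(1)}.
\]
\end{proof}

\end{document}
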